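\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tv}{\operatorname{tv}}
\newcommand{\bA}{\mathbf A}
\newcommand{\hA}{\hat{\mathbf A}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Knot contact homology and Steinberg symbols}
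\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which polynomials occur as factors of the three-variable augmentation polynomial of a knot. An irreducible polynomial $P(\lambda,\mu,U)$ occurs if and only if, on the surface $P=0$, a nonzero multiple of the Steinberg symbol $\{\lambda,\mu\}$ has the form $\{U,\nu\}$. Any finite set of such factors occurs for a single knot. For example, every quiver curve is part of the augmentation variety of a knot, and for curves of genus zero the criterion can be read from the Newton polygon. The augmentations are built from words in complex reflections, by means of a monodromy theorem for braid groups.
\end{abstract}

\maketitle

\section{Introduction}

The knot contact homology $HC_*(K)$ of a knot $K\subset\mathbb R^3$ is an algebra over $\Z[\lambda^{\pm1},\mu^{\pm1},U^{\pm1}]$ (see \cite{EENSa,EENSb,Ng11,Ng14}). The values of its augmentations on $\lambda,\mu,U$ sweep out the \emph{augmentation variety} $V_K\subset(\C^*)^3$, whose equation is the \emph{augmentation polynomial} $\Aug_K(\lambda,\mu,U)$. Viewed as a family of curves parametrized by $U$, this variety has been proposed as the mirror curve that governs the colored HOMFLY polynomials of $K$ \cite{AV,AENV}.

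At $U=1$ augmentations are described by representations of the knot group. This is how the $A$-polynomial enters the subject \cite{Ng08}, and Cornwell \cite{Cor14,Cor17} used such representations to account for the factors that the $A$-polynomial misses. He pointed to the full coefficient ring as the next case to understand. There the augmentation polynomial has been computed for small knots and for torus knots \cite{Ng14,HS}, and has been compared with the planar limit of Chern--Simons theory \cite{WZ}. In this paper we solve the realization problem over the full coefficient ring: we say exactly which points, and which surfaces, lie on the augmentation variety of some knot.

The letter $F$ always denotes an algebraically closed field of characteristic zero. We write $V_K(F)$ for the set of triples $(\epsilon(\lambda),\epsilon(\mu),\epsilon(U))$, where $\epsilon:HC_0(K)\to F$ is a ring homomorphism. Thus $V_K$ is the Zariski closure of $V_K(\C)$. For a field $L$, the group $K_2(L)$ is generated by bimultiplicative symbols $\{x,y\}$, with $x,y\in L^*$, subject to $\{x,1-x\}=0$.

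\subsection{Results}
Call a point $(\lambda,\mu,U)\in(F^*)^3$ \emph{admissible} if
\[\{\lambda,\mu\}=\{U,\nu\}\quad\text{in }K_2(F),\text{ for some }\nu\in F^*.\]

\begin{thm}\label{ThmPoints}
{\rm(i)} For every knot $K$, all points of $V_K(F)$ are admissible.

{\rm(ii)} Every finite set of admissible points with $U\ne1$ is contained in $V_K(F)$ for some knot $K$.
\end{thm}

Part (i) is the easy direction, and adapts an argument for the $A$-polynomial from \cite{CCGLS}. The substance of the paper is the converse (ii). By (i), $V_K$ is a proper subvariety (see Section \ref{SecFactors}), and we take $\Aug_K$ to be the reduced polynomial that cuts out its two-dimensional components. Applying Theorem \ref{ThmPoints} at generic points classifies the possible factors.

\begin{thm}\label{ThmFactors}
Let $P\in\C[\lambda^{\pm1},\mu^{\pm1},U^{\pm1}]$ be irreducible, and let $\C(P)$ be the function field of the surface $P=0$. Then $P$ divides $\Aug_K$ for some knot $K$ if and only if
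\[N\{\lambda,\mu\}=\{U,\nu\}\quad\text{in }K_2(\C(P))\]
for some $N\ge1$ and $\nu\in\C(P)^*$. Any finitely many such polynomials divide the augmentation polynomial of a single knot.
\end{thm}

In genus zero the criterion is elementary. Let $k$ be an algebraic closure of $\C(U)$, and regard $P$ as a polynomial in $\lambda,\mu$ over $k$. The terms of $P$ along an edge of its Newton polygon form an \emph{edge polynomial} in one variable.

\begin{thm}\label{ThmNewton}
Let $P$ be irreducible and not a polynomial in $U$ alone. If $P$ divides $\Aug_K$ for some knot $K$, then each root $x\in k^*$ of each edge polynomial satisfies $x^N=U^j$ for some $N\ge1$ and $j\in\Z$. The converse holds if the components of the curve $P=0$ over $k$ have genus zero.
\end{thm}

For instance, $\lambda+\mu-1$, $\lambda+\mu-U$, $\lambda-1$ and $\mu-1$ all divide the three-variable augmentation polynomial of one knot, while $\lambda+\mu-U-1$ divides none.

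The knots--quivers correspondence \cite{KRSS,EKL} proposes to describe the mirror curve of a knot by equations
\begin{equation}\label{EqQuiver}
1-z_i=\pm\mu^{n_i}U^{l_i}\prod_jz_j^{Q_{ij}},\qquad\lambda=\prod_iz_i^{n_i},
\end{equation}
where $z_i\in\C^*$, the $n_i,l_i$ are integers, and $Q$ is a symmetric integer matrix. Our results show that, in the opposite direction, every such system is seen by a knot.

\begin{cor}\label{CorExamples}
Each of the following is contained in $V_K$ for some knot $K$:
\begin{enumerate}
\item[(a)] the union of the two-dimensional components of the closure of the set of $(\lambda,\mu,U)$ for which a given system \eqref{EqQuiver} has a solution;
\item[(b)] the surface $A_M(\lambda,\mu)=0$, with $U$ arbitrary, where $A_M$ is the $A$-polynomial of a compact orientable $3$-manifold with torus boundary;
\item[(c)] any finite set of points with algebraic coordinates and $U\ne1$.
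\end{enumerate}
\end{cor}

The closest earlier results concern representations. The symbol is torsion on each component of an $A$-polynomial curve \cite{CCGLS}. Guilloux and March\'e \cite{GM}, following Ghys, proved a converse in which the $3$-manifold is allowed to be arbitrary. Johnson and Livingston \cite{JL} characterized the images of a meridian and longitude under surjections from knot groups. In physics, torsion of the symbol was proposed as a quantizability condition in \cite{GS}, powers of $U$ were observed in edge polynomials in \cite{FGS}, and a variable dual to $U$ was studied in \cite{EGG}.

The converses in \cite{GM,JL} rest on building a $3$-manifold that carries a given representation. This does not apply when $U\ne1$. In that case an augmentation of a closed $n$-braid is not given by a representation of the knot group. It involves an invertible $n\times n$ matrix, so every added strand enlarges the problem. We read the augmentation equations as saying that the braid conjugates a word of pseudo-reflections by a M\"obius function of their product. The eigenvalue of the reflections is a free parameter, and we take it to be a root of unity. We then look for solutions in which the $n$-dimensional representation is an extension of a $5$-dimensional one by a trivial one. On the quotient the only obstruction is a symbol, by an argument in the style of Conway and Parker (see \cite{FV,Wood}). On the trivial part we show that the braid monodromy contains the full elementary group. The use of transvections for such a purpose goes back to \cite{Loo,Ven}. Our construction gives no bound on the braid index of $K$, and no information on the remaining factors of $\Aug_K$.

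Section \ref{SecBackground} recalls the presentation of $HC_0(K)$ and the facts from $K$-theory that we use. In Section \ref{SecWords} we translate augmentations into words of reflections and prove Theorem \ref{ThmPoints}(i). Section \ref{SecConstruct} proves Theorem \ref{ThmPoints}(ii), assuming the monodromy theorem, which is proved in Section \ref{SecMonodromy}. The remaining results are deduced in Section \ref{SecFactors}.

\section{Knot contact homology and $K$-theory}\label{SecBackground}

\subsection{Knot contact homology}
We follow the conventions of \cite[\S3]{Ng14}. The reader may take Theorem \ref{ThmHC0} as the definition of $HC_0(K)$.

Let $\mathcal A_n$ be the free unital ring on generators $a_{ij}$, $1\le i\ne j\le n$. The homomorphism $\phi:B_n\to\operatorname{Aut}\mathcal A_n$ is defined as follows, where $i\ne k,k+1$:
\[\phi_{\sigma_k}:\ \begin{cases}
a_{ki}\mapsto a_{k+1,i}-a_{k+1,k}a_{ki},& a_{k+1,i}\mapsto a_{ki},\\
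a_{ik}\mapsto a_{i,k+1}-a_{ik}a_{k,k+1},& a_{i,k+1}\mapsto a_{ik},\\
a_{k,k+1}\mapsto-a_{k+1,k},& a_{k+1,k}\mapsto-a_{k,k+1}.
\end{cases}\]
The other generators are fixed. After adding an idle strand $*=n+1$, define matrices $\Phi^L_B,\Phi^R_B$ by
\[\phi_B(a_{i*})=\sum_j(\Phi^L_B)_{ij}a_{j*},\qquad\phi_B(a_{*i})=\sum_ja_{*j}(\Phi^R_B)_{ji}.\]
Let $S_+$ and $S_-$ be the upper and lower triangular matrices with $1$ on the diagonal and $a_{ij}$ in the remaining places. Put
\[\bA=S_+-\mu S_-,\qquad\hA=US_+-\mu S_-.\]
A check on generators gives
\begin{equation}\label{EqS}
\phi_B(S_\pm)=\Phi^L_BS_\pm\Phi^R_B.
\end{equation}

\begin{thm}[\cite{EENSa,EENSb,Ng11,Ng14}]\label{ThmHC0}
Let the knot $K$ be the closure of $B\in B_n$, let $w$ be the writhe of $B$, and let $\Lambda=\diag(\lambda\mu^wU^{-(w-n+1)/2},1,\dots,1)$. Then $HC_0(K)$ is the quotient of $\mathcal A_n\otimes\Z[\lambda^{\pm1},\mu^{\pm1},U^{\pm1}]$ by the relations
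\begin{equation}\label{EqAug}
\bA=\Lambda\phi_B(\bA)\Lambda^{-1},\qquad\hA=\Lambda\Phi^L_B\bA,\qquad\bA=\hA\Phi^R_B\Lambda^{-1}.
\end{equation}
\end{thm}

By \eqref{EqS}, the third relation follows from the first two.

\subsection{Steinberg symbols}
We write $\EL_d(R)$ for the group generated by the elementary matrices $e_{ij}(c)$ over a commutative ring $R$. It contains the diagonal matrices of determinant $1$. For $d\ge3$ it is perfect, and it is finitely generated if the ring $R$ is. We use the following standard facts.

\smallskip\noindent(K1) Symbols are antisymmetric, and $K_2(F)$ is uniquely divisible \cite{BT}. In $K_2(F)$ we have $\{x,x\}=0$, and every symbol involving a root of unity vanishes.

\smallskip\noindent(K2) Let $F$ be an algebraic closure of $L$, and let $\lambda,\mu,U\in L^*$. Then $(\lambda,\mu,U)$ is admissible if and only if $N\{\lambda,\mu\}=\{U,\nu\}$ in $K_2(L)$ for some $N\ge1$ and $\nu\in L^*$. One direction is the transfer from a finite extension, and the other is (K1).

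\smallskip\noindent(K3) The Steinberg group $\operatorname{St}_5(F)$ is the universal central extension of $\SL_5(F)$. In it, the commutator of lifts of diagonal matrices $g,h$ is $\sum\{g_i,h_i\}$ \cite[\S\S5, 8, 9, 11]{Mil71}. Now let $\FF$ be a finite product of algebraically closed fields of characteristic zero, and compute symbols in each factor. It follows that in any central extension of $\SL_5(\FF)$ the commutator of lifts of diagonal matrices depends only on $\sum\{g_i,h_i\}$, and is trivial when this sum is zero.

\smallskip\noindent(K4) Commuting matrices $g,h\in\GL_d(F)$ define a map from the torus to $B\GL_d(F)$. Composing with $g\mapsto\diag(g,\det g^{-1})$ gives a class $g\star h\in H_2(\SL(F))=K_2(F)$. If $g,h$ are put in triangular form simultaneously, with diagonal entries $g_i,h_i$, then
\[g\star h=\sum\{g_i,h_i\}+\{\det g,\det h\}.\]
For diagonal matrices this is \cite[\S8]{Mil71}. The triangular case follows, because the unitriangular group lifts to a normal subgroup of the preimage of the triangular group, and this lift meets $K_2(F)$ trivially.

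\smallskip\noindent(K5) If $R$ is Noetherian and $d\ge\dim R+2$, then a matrix in $\GL_d(R)$ with trivial class in $K_1(R)$ lies in $\EL_d(R)$ \cite{Bass,Vas}.

\smallskip
The next identity is the source of the admissibility condition.

\begin{lem}\label{LemSymbol}
Let $U,s_1,s_2\in F^*$ and $\psi(z)=U(z-s_2)/(z-s_1)$. Let $z_1,\dots,z_d\in F^*\setminus\{s_1,s_2\}$ have product a root of unity, and put $\chi(s)=\prod(z_i-s)$. Then
\[\sum_i\{\psi(z_i),z_i\}=\{\chi(s_2),s_2\}-\{\chi(s_1),s_1\}.\]
\end{lem}

\begin{proof}
Since $z-s=-s(1-z/s)$, we have $\{z-s,z/s\}=\{s,z\}$. So $\{z-s,z\}=\{z-s,s\}+\{s,z\}$. Sum over $z=z_i$. The terms $\{s,z_i\}$ and $\{U,z_i\}$ add up to zero by (K1).
\end{proof}

\section{Words of reflections and the symbol of an augmentation}\label{SecWords}

\subsection{Words and weighted braids}
Let $R$ be a commutative ring, let $\kappa$ and $1-\kappa$ be units of $R$, and let $V$ be a free $R$-module of finite rank. A \emph{label} is a pair $p=(u,v)\in V\times V^*$ with $v(u)=1-\kappa$. It determines the pseudo-reflection $r_p(z)=z-v(z)u$, which multiplies $u$ by $\kappa$ and fixes $\ker v$. The group $\GL(V)$, and in particular the group of scalars, acts on labels by $g\cdot p=(gu,vg^{-1})$. A \emph{word} is a finite sequence $\omega=p_1\cdots p_n$ of labels $p_i=(u_i,v_i)$. Its \emph{product} is $D(\omega)=r_{p_1}\cdots r_{p_n}$, and $g\cdot\omega$ is the result of applying $g$ to every label.

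Braids, read from left to right, act on words by the Hurwitz rule
\[\sigma_k:\quad p_k\,p_{k+1}\ \longmapsto\ (r_{p_k}\cdot p_{k+1})\,p_k.\]
An invertible diagonal matrix $\Lambda$ acts by rescaling the $i$th label by $\Lambda_{ii}$. Together these give an action of $(R^*)^n\rtimes B_n$, whose elements we call \emph{weighted braids}. Each weighted braid $\gamma=(B,\Lambda)$ is a braid $B$ followed by a rescaling $\Lambda$. It has a permutation, a writhe $w(\gamma)$, and a \emph{weight} $\wt(\gamma)=\det\Lambda$.

A word has a universal lift. Let $X$ and $Y$ be free modules with bases $x_i$ and $y_i$, $1\le i\le n$. Map them to $V$ and $V^*$ by $x_i\mapsto u_i$ and $y_i\mapsto v_i$, and pull back the natural pairing to a form $\Gamma$ on $X\times Y$. The \emph{lifted reflections}
\[\tilde r_ix=x-\Gamma(x,y_i)x_i,\qquad\tilde r_iy=y+\kappa^{-1}\Gamma(x_i,y)y_i\]
preserve $\Gamma$. Weighted braids act on the lifted labels $(x_i,y_i)$ by the same rules as above, and preserve the product $C=\tilde r_1\cdots\tilde r_n\in\GL(X)$. A weighted braid $\gamma$ takes the bases $x_i,y_i$ to new bases $x_i',y_i'$. Define $\Psi_\gamma\in\GL(X)$ and $\Psi^Y_\gamma\in\GL(Y)$ by $x_i\mapsto x_i'$ and $y_i\mapsto y_i'$. The matrix of $\Psi_\gamma$ depends only on $\gamma$ and $\omega$. Hence $\Psi_{\gamma\gamma'}=\Psi_\gamma\Psi_{\gamma'}$ whenever $\gamma$ fixes $\omega$, where $\gamma\gamma'$ means that $\gamma$ is applied first.

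We view elements of $X$ as row vectors. Assign values in $R$ to the $a_{ij}$ by requiring that $\Gamma$ have matrix $S_--\kappa S_+$. Let $\pair{\ }{\ }$ be the perfect pairing on $X\times Y$ with matrix $S_-$, so that
\begin{equation}\label{EqPairing}
\pair{x_i}{y_j}=v_j(u_i)\ \text{ if }i>j,\qquad\pair{x_i}{y_i}=1,\qquad\pair{x_i}{y_j}=0\ \text{ if }i<j.
\end{equation}
The relation between words of pseudo-reflections and pairs of triangular matrices is classical; see \cite{Boa}. We need it in the following form.

\begin{lem}\label{LemDictionary}
Let $\gamma=(B,\Lambda)$ be a weighted braid.
\begin{enumerate}
\item[(a)] The matrix of $\Psi_\gamma$ is $\Lambda\Phi^L_B$, and $\det\Psi_\gamma=(-1)^{w(\gamma)}\wt(\gamma)$. The triangular matrices of the word $\gamma(\omega)$ are $\Lambda\phi_B(S_\pm)\Lambda^{-1}$. Formula \eqref{EqPairing} holds for the bases $x_i',y_i'$ with the labels of $\gamma(\omega)$.
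\item[(b)] For all $x,y$ we have $\pair{x-Cx}{y}=\Gamma(x,y)$. If $\mu,U\in R^*$ and we set
\begin{equation}\label{EqPsi}
s_1=\kappa\mu,\qquad s_2=\kappa\mu/U,\qquad\psi(z)=U\frac{z-s_2}{z-s_1},
\end{equation}
then $\bA=\kappa^{-1}(C-s_1)S_-$ and $\hA=\kappa^{-1}U(C-s_2)S_-$. In particular $\hA\bA^{-1}=\psi(C)$ when $\bA$ is invertible.
\item[(c)] If $\gamma(\omega)=t\cdot\omega$ with $t\in\GL(V)$, then $\Psi_\gamma$ covers $t$ and commutes with $C$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\sigma_k$ we have $x_k'=x_{k+1}-a_{k+1,k}x_k$ and $y_k'=y_{k+1}-a_{k,k+1}y_k$, while $x'_{k+1}=x_k$ and $y'_{k+1}=y_k$. These are the substitutions that define $\Phi^L_{\sigma_k}$ and $\Phi^R_{\sigma_k}$. Part (a) now follows from \eqref{EqS} by induction on the length of $B$.

For (b), apply $\tilde r_n,\dots,\tilde r_1$ to $x$ in turn. This gives $x-Cx=\sum c_jx_j$, where
\[c_j=\Gamma(x,y_j)-\sum_{i>j}c_i\Gamma(x_i,y_j).\]
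That equation says $\pair{x-Cx}{y_j}=\Gamma(x,y_j)$. So $C$ has matrix $\kappa S_+S_-^{-1}$, and the formulas follow.

In (c), the reflection of the lifted label $(x_i',y_i')$ is $\Psi_\gamma\tilde r_i\Psi_\gamma^{-1}$, and the product of these reflections is still $C$.
\end{proof}

\subsection{The symbol of an augmentation}
\leavevmode

\vspace*{6pt}
\noindent{\bf Theorem \ref{ThmPoints}(i).} {\it For every knot $K$, all points of $V_K(F)$ are admissible.}

\begin{proof}
Take a solution of \eqref{EqAug} in $F$, and let $\gamma=(B,\Lambda)$. Let $M$ be the exterior of the closed braid in a solid torus. The group $\pi_1M$ is generated by meridians $g_1,\dots,g_n$ and an element $z$ that conjugates them by the Artin automorphism of $B$. So a word $\omega$ with $\gamma(\omega)=t\cdot\omega$ defines a representation $\varrho$, with $\varrho(g_i)=r_{p_i}$ and $\varrho(z)=t$. The boundary tori of $M$ have groups $\langle g_1\cdots g_n,z\rangle$ and $\langle g_1,\ell\rangle$, where $\ell$ is a longitude of $K$. They are homologous, and so
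\begin{equation}\label{EqTori}
t\star D(\omega)=\pm\,r_{p_1}\star\varrho(\ell).
\end{equation}

Suppose that $U\ne1$. If $\bA y=0$, then $\hA y=0$ by \eqref{EqAug}, and hence $(U-1)S_+y=0$. So $\bA$ and $\hA$ are invertible. Take $\kappa=-1$ and $V=X$, with $u_i=x_i$ and $v_i=\Gamma(\cdot,y_i)$, where $\Gamma$ has matrix $S_-+S_+$. By the second relation in \eqref{EqAug} and Lemma \ref{LemDictionary}, $\gamma$ takes $u_i$ to $tu_i$, where $t=\psi(C)$. By the first relation it preserves the numbers $v_j(u_i)$. Therefore $\gamma(\omega)=t\cdot\omega$.

The eigenvalues of $r_{p_1}$ are $\pm1$, so the right side of \eqref{EqTori} vanishes. Also $D(\omega)=C$ has determinant $\pm1$. By (K4) and Lemmas \ref{LemSymbol} and \ref{LemDictionary}(b),
\[\{U^{-n}\det\hA,\ \mu/U\}=\{\det\bA,\mu\}.\]
Since $\det\hA/\det\bA=\pm\lambda\mu^wU^{-(w-n+1)/2}$, this rearranges to
\[\{\lambda,\mu\}=\{U,\ \mu^{(w+n+1)/2}/\det\hA\}.\]

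Now suppose that $U=1$. We must show $\{\lambda,\mu\}=0$, and may assume $\mu\ne1$. Take $\kappa=\mu^{-1}$, so that $\Gamma$ has matrix $-\kappa\bA$, and let $V$ be the quotient of $X$ by the left kernel of $\Gamma$. The relations \eqref{EqAug} say that $\gamma$ fixes the resulting word, so we may take $t=1$. Follow the first strand around the closed braid. This gives a longitude for which $\varrho(\ell)$ is a product of reflections $r_{p_i}^{\pm1}$ and multiplies $u_1$ by $\wt(\gamma)^{-1}=\lambda^{-1}\mu^{-w}$. By (K4), equation \eqref{EqTori} reads $0=\pm\{\mu,\lambda\}$.
\end{proof}

\section{Constructing augmentations}\label{SecConstruct}

In this section and the next, $q$ is an odd prime, $\zeta$ is a primitive $q$th root of unity, and $R$ is a nonzero commutative $\Z[\zeta,1/q]$-algebra. Then $1-\zeta$ is a unit. We take $\kappa=\zeta$ and $V=R^5$.

Let $p_0$ be the label whose vector is the first basis vector and whose reflection is $r_0=\diag(\zeta,1,1,1,1)$. Let $G(R)$ be the group generated by $\EL_5(R)$ and $r_0$. From now on, all labels are taken from the orbit
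\[\Omega(R)=\EL_5(R)\cdot p_0.\]
This set is stable under rescaling and under $G(R)$. The commutator of $r_0$ with $e_{1j}(c)$ is $e_{1j}((\zeta-1)c)$, and similarly for $e_{j1}(c)$. So the reflections of the labels generate $G(R)$, and finitely many of them suffice when $R$ is finitely generated.

\subsection{Blocks and rich words}
A \emph{block} is a string of $q$ consecutive equal labels. Its product is the identity. Let $P$ be a block with label $(u,v)$, and number its positions $1,\dots,q$. Put
\[e_P=\sum_{i=1}^q\zeta^{-i}x_i,\qquad e_P^*=\sum_{i=1}^q\zeta^{i-1}y_i.\]
These map to zero in $V$ and $V^*$. The product $\tilde r_1\cdots\tilde r_q$ acts by
\begin{equation}\label{EqBlock}
x\mapsto x-\Gamma(x,y_1)e_P,\qquad y\mapsto y+\Gamma(x_1,y)e_P^*.
\end{equation}

\begin{lem}\label{LemPush}
A block $P$ can be moved past other labels by a braid without changing any label. Moreover, let $g$ be a product of lifted reflections $\tilde r_s^{\pm1}$ with $s\notin P$. Then there is a pure braid, with writhe divisible by $2q$, that has the following effect. Modulo $Re_P$ and $Re_P^*$, it fixes $(x_s,y_s)$ for $s\notin P$ and replaces $(x_i,y_i)$ by $(gx_i,gy_i)$ for $i\in P$. It does not change the differences $x_i-x_j$ and $y_i-y_j$ for $i,j\in P$.
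\end{lem}

\begin{proof}
There are two ways to exchange $P$ with a neighboring strand $s$. In the first, the lifts of $P$ are unchanged, and by \eqref{EqBlock} the lifts of $s$ change by multiples of $e_P$ and $e_P^*$. This proves the first claim. In the second, the lifts of $s$ are unchanged and $\tilde r_s^{\pm1}$ is applied to the lifts of $P$. This adds one and the same vector to all $x_i$, $i\in P$, and likewise for the $y_i$. In particular $e_P$ and $e_P^*$ are unchanged.

Bring $P$ next to $s$ by exchanges of the first kind. Then take it once around $s$, using one exchange of each kind, and bring it back the way it came. This realizes $g=\tilde r_s^{\pm1}$ with writhe $\pm2q$. The general case follows by composition.
\end{proof}

In particular, if the reflections of the labels outside $P$ generate $G(R)$, then a pure braid can change the label of $P$ to any element of $\Omega(R)$ while fixing all other labels. We call this \emph{relabeling} $P$.

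\begin{defn}\label{DefRich}
A word $\omega$ is \emph{rich} if $D(\omega)-1$ is invertible and $\omega$ contains disjoint strings $I,J$, each of $q+1$ consecutive equal labels, with the following property. The reflections of the labels outside $I\cup J$ generate $G(R)$, and the vectors of these labels include the standard basis of $V$.
\end{defn}

For a rich word the maps $X\to V$ and $Y\to V^*$ are onto. Let $E$ and $E^Y$ be their kernels. The map $C$ is the identity on $E$ and covers $D(\omega)$. As $D(\omega)-1$ is invertible,
\begin{equation}\label{EqSplit}
X=E\oplus V',\qquad\text{where }V'=(C-1)X\text{ maps isomorphically to }V.
\end{equation}
We regard $\GL(E)$ as a subgroup of $\GL(X)$, acting trivially on $V'$. The following is our monodromy theorem. We use it now and prove it in Section \ref{SecMonodromy}.

\begin{thm}\label{ThmMonodromy}
Let $\omega$ be a rich word of length $n$. Then $E$ has a basis of $n-5$ elements for which every element of $\EL_{n-5}(R)$ equals $\Psi_\gamma$, for some pure braid $\gamma$ of writhe zero that fixes $\omega$.
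\end{thm}

\subsection{From moves to augmentations}
A \emph{move} on a word is an application of some $\sigma_k^{\pm1}$, or the insertion or deletion of a block. Write $\tau\sim\tau'$ if the words $\tau,\tau'$ are joined by a chain of moves. Write $\tau\sim_l\tau'$ if there is such a chain in which every word has length at most $l$. Applying an element of $G(R)$, or a homomorphism of $\Z[\zeta]$-algebras, takes chains to chains.

\begin{lem}\label{LemMoves}
Let $\FF$ be a finite product of algebraically closed fields of characteristic zero. Words over $\FF$ modulo $\sim$ form a group under concatenation. Let $g,h\in\SL_5(\FF)$ be diagonal, and let $\eta$ be a word with product $h$. Then $g\cdot\eta=z\eta$ in this group, where $z$ is a central element that depends only on $\sum\{g_i,h_i\}$ and is trivial when the sum is zero.
\end{lem}

\begin{proof}
The inverse of a label is $q-1$ copies of it. The product $D$ is a homomorphism onto $G(\FF)$. For any word $\theta$ and label $p$, Hurwitz moves give $\theta p\sim(D(\theta)\cdot p)\theta$. So the kernel of $D$ is central, and $g\cdot\eta$ is the conjugate of $\eta$ by a lift of $g$. Now apply (K3) to the preimage of $\SL_5(\FF)$.
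\end{proof}

In the next statement $s_1,s_2$ and $\psi$ are given by \eqref{EqPsi} with $\kappa=\zeta$.

\begin{prop}\label{PropBuild}
Let $R$ be finitely generated. Let $\mu,U\in R^*$, and let $D\in\SL_5(R)$ be diagonal. Suppose that:
\begin{enumerate}
\item $1-s_1$, $1-s_2$, $D-1$, $D-s_1$ and $D-s_2$ are invertible;
\item $\psi(D)=ct'$ with $c\in R^*$ and $\det t'=1$, and $\zeta$, $c$ and $\psi(1)$ are $q$th powers in $R^*$;
\item there is a word $\tau$ with product $D$ such that $\tau\sim_lt'\cdot\tau$;
\item $\rho$ is a concatenation of blocks whose reflections generate $G(R)$ and whose vectors include the standard basis.
\end{enumerate}
Let $n$ be a multiple of $q$ with $n\ge l+2|\rho|+4q+\dim R+7$. Then there are a knot $K$ and a homomorphism $\epsilon:HC_0(K)\to R$ that takes the given values on $\mu$ and $U$ and satisfies
\[(-\mu)^{n-1}\epsilon(\lambda)=\psi(1)^{n-5}\det\psi(D).\]
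\end{prop}

\begin{proof}
The length $|\tau|$ is a multiple of $q$, because $\det D=1$. Let $\omega=\tau\theta\rho\rho$, where $\theta$ consists of enough blocks with label $p_0$ to make the total length $n$. This word has product $D$. It is rich, with $I$ and $J$ inside $\theta$. Put $t=\psi(D)$ and $T=\psi(C)$. In the splitting \eqref{EqSplit}, $T$ is the scalar $\psi(1)$ on $E$ and is $t$ on $V'\cong V$. We will find a weighted braid $\gamma$ with $\gamma(\omega)=t\cdot\omega$ and $\Psi_\gamma=T$.

\smallskip
{\bf The action on labels.} We imitate the chain from $\tau$ to $t'\cdot\tau$ by braids, using $\theta$ as a store of blocks. To delete a block, move it into the store. To insert a block, take one from the store, relabel it, and move it into place. The store is large enough because $|\tau|+|\theta|\ge l$, and relabeling is possible because $\rho$ is present. We arrive at $(t'\cdot\tau)\theta'\rho\rho$, where $\theta'$ is a concatenation of blocks.

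Relabel $\theta'$ to $t'\cdot\theta$. Then relabel the first copy of $\rho$ to $t'\cdot\rho$, using the second. The reflections of $t'\cdot\rho$ still generate $G(R)$, so we can do the same to the second copy. Finally rescale every label by $c$. The result is a weighted braid $\gamma$ of weight $c^n$ with $\gamma(\omega)=t\cdot\omega$.

\smallskip
{\bf Permutation, writhe and determinant.} We may precompose $\gamma$ with any weighted braid that fixes $\omega$. If $p_k=p_{k+1}$, then $\sigma_k$ only rescales the $k$th label by $\zeta$. Following it by the inverse rescaling gives a weighted braid of writhe $1$ and weight $\zeta^{-1}$ that fixes the word.

Let $P$ be a block of $\theta$. The construction just described applies inside $P$. It also applies to any other strand $s$ and an end strand of $P$: relabel $P$ to match $s$, move it next to $s$, make the exchange, and undo the first two steps. The resulting transpositions generate the symmetric group. So we can make the permutation of $\gamma$ an $n$-cycle. Then $w(\gamma)\equiv n-1\pmod 2$, and squares of these elements let us arrange $w(\gamma)=n-1$. The weight is now $c^n$ times a power of $\zeta$.

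By (2), and because $q$ is odd, $\det T/\det\Psi_\gamma=b^q$ for some $b\in R^*$. Relabel $P$ from $p_0$ to $b^{-1}\cdot p_0$, and then rescale its labels by $b$. This is a pure weighted braid of weight $b^q$ that fixes $\omega$. Its writhe is divisible by $2q$, and can be cancelled by a power of $\sigma_k^{2q}$ inside $P$, which also fixes $\omega$. After precomposing with this element we have $\det\Psi_\gamma=\det T$.

\smallskip
{\bf The action on $E$.} By Lemma \ref{LemDictionary}(c), $\Theta=T\Psi_\gamma^{-1}$ commutes with $C$ and covers the identity of $V$. It therefore lies in $\GL(E)$. The matrix $\Lambda\Phi^L_B$ of $\Psi_\gamma$ is a product of diagonal, elementary and permutation matrices. The map $T$ is diagonal in a basis adapted to \eqref{EqSplit}. So the classes of both in $K_1(R)$ are represented by their determinants, and $\Theta$ has trivial class. By (K5), $\Theta\in\EL_{n-5}(R)$. Theorem \ref{ThmMonodromy} now provides a pure braid of writhe zero that fixes $\omega$ and induces $\Theta$. After precomposing with it, $\Psi_\gamma=T$.

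\smallskip
{\bf The augmentation.} Write $\gamma=(B,\Lambda)$. The permutation is an $n$-cycle, so the closure $K$ of $B$ is a knot. For the same reason we can rescale $\omega$, and conjugate $\gamma$ accordingly, so that $\Lambda=\diag(\wt(\gamma),1,\dots,1)$. This only rescales the bases of $X$ and $Y$.

Give the $a_{ij}$ the values attached to $\omega$, and put $\epsilon(\lambda)=\mu^{1-n}\wt(\gamma)$. As $w=n-1$, our $\Lambda$ is the matrix of Theorem \ref{ThmHC0}. The words $\omega$ and $t\cdot\omega$ have the same $a_{ij}$, which gives the first relation in \eqref{EqAug}. The equality $\Psi_\gamma=\psi(C)$ is the second relation, by Lemma \ref{LemDictionary}. The formula for $\epsilon(\lambda)$ is the equality $\det\Psi_\gamma=\det T$.
\end{proof}

\subsection{Choosing the product}
The value of $\epsilon(\lambda)$ in Proposition \ref{PropBuild} depends on $n$, so $D$ must be chosen in terms of $n$. But $n$ must be large in terms of the chain in (3), which depends on $D$. We avoid this circle by bounding the length of the words in the chain uniformly.

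\vspace*{6pt}
\noindent{\bf Theorem \ref{ThmPoints}(ii).} {\it Every finite set of admissible points with $U\ne1$ is contained in $V_K(F)$ for some knot $K$.}

\begin{proof}
Let $\FF$ be a product of copies of $F$, one for each point. The points together give units $\lambda,\mu,U,\nu$ of $\FF$ such that $\{\lambda,\mu\}=\{U,\nu\}$ and $1-U$ is a unit. It suffices to find a homomorphism $HC_0(K)\to\FF$ with the values $\lambda,\mu,U$. Choose $q$ and $\zeta\in F$ so that $1-s_1$ and $1-s_2$ are units. Then $0,1,s_1,s_2$ are distinct in each factor.

For units $a,b$ put $o(a,b)=\{b,s_2\}-\{a,s_1\}$. Define
\[\alpha=\frac{-U}{1-s_1},\qquad\beta=\frac{\mu}{1-s_2},\qquad a_0=\frac{-\mu(1-s_1)^5}{\lambda\nu},\qquad b_0=\frac{(1-s_2)^5}{\nu}.\]
Using (K1) and $\{1-s_j,s_j\}=0$, we find
\begin{equation}\label{EqObstruction}
o(\alpha,\beta)=\{\mu,\mu/U\}-\{U,\mu\}=0,\qquad o(a_0,b_0)=\{\lambda,\mu\}-\{U,\nu\}=0.
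\end{equation}
For each positive multiple $n$ of $q$, let $a_n=a_0\alpha^n$ and $b_n=b_0\beta^n$. By interpolation there is a diagonal $5\times5$ matrix $D_n$ over $\FF$ for which $\det(D_n-s)$ takes the values $1,1,a_n,b_n$ at $s=0,1,s_1,s_2$. These values were chosen so that
\begin{equation}\label{EqTarget}
\psi(1)^{n-5}\det\psi(D_n)=U^n\Big(\frac{1-s_2}{1-s_1}\Big)^{n-5}\frac{b_n}{a_n}=(-\mu)^{n-1}\lambda.
\end{equation}
Write $\psi(D_n)=c_nt_n'$ with $\det t_n'=1$. It remains to find one $n$ for which Proposition \ref{PropBuild} applies to $D_n$ over a subring of $\FF$.

\smallskip
{\bf Four chains.} Put
\[g(a,b)=\diag(b,\ a^{-1},\ ab^{-1},\ 1,\ 1),\qquad h=\diag(s_2,\ s_1,\ 1,\ (s_1s_2)^{-1},\ 1).\]
The sum of the symbols of corresponding entries of $g(a,b)$ and $h$ is $o(a,b)$. Let $\eta$ be a word over $\FF$ with product $h$. By Lemma \ref{LemMoves} and \eqref{EqObstruction}, there are a word $\eta^*$ and chains
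\begin{equation}\label{EqThree}
\eta\eta^*\sim\emptyset,\qquad g(\alpha,\beta)\cdot\eta\sim\eta,\qquad g(a_0,b_0)\cdot\eta\sim\eta.
\end{equation}

Choose a nonprincipal ultrafilter on the positive multiples of $q$. The ultrapower $\FF'\supset\FF$ is again a finite product of algebraically closed fields. Let $D,t',c,a,b$ be the classes of the sequences $D_n,t_n',c_n,a_n,b_n$, and let $\tau$ be a word over $\FF'$ with product $D$. By Lemma \ref{LemSymbol}, and because $\det D=1$, the sum of the symbols of corresponding entries of $t'$ and $D$ is $o(a,b)$. So Lemma \ref{LemMoves} gives a fourth chain
\begin{equation}\label{EqFourth}
(t'\cdot\tau)\,\eta\ \sim\ \tau\,(g(a,b)\cdot\eta).
\end{equation}

Choose a finitely generated subring $R'\subset\FF'$ with the following properties. It contains $\zeta$, $1/q$, and all the units named above together with their inverses. Conditions (1) and (2) of Proposition \ref{PropBuild} hold over $R'$. All labels in the four chains lie in $\Omega(R')$. Choose also a word $\rho$ over $R'$ as in condition (4).

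\smallskip
{\bf Specialization.} The ring $R'$ is finitely presented. Take a finite generating set that includes the named elements, and represent each generator by a sequence, using the given sequences for the named elements and constant sequences for those in $\FF$. For all $n$ in some set belonging to the ultrafilter, the $n$th terms satisfy the defining relations. They then define a homomorphism $f_n:R'\to\FF$ that fixes the named elements of $\FF$ and sends $D,t',c,a,b$ to $D_n,t_n',c_n,a_n,b_n$.

Let $R_n=f_n(R')$. Then $\dim R_n\le\dim R'$, and conditions (1), (2) and (4) hold over $R_n$, the last with the image of $\rho$. Apply $f_n$ to the four chains, keeping the same names for the words. We have
\[g(a_n,b_n)=g(a_0,b_0)\,g(\alpha,\beta)^n.\]
So we can join $g(a_n,b_n)\cdot\eta$ to $\eta$ by $n$ translates of the second chain in \eqref{EqThree}, followed by the third chain. The number of moves grows with $n$, but the lengths of the words do not. Using \eqref{EqFourth} we obtain
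\[t_n'\cdot\tau\ \sim\ (t_n'\cdot\tau)\eta\eta^*\ \sim\ \tau(g(a_n,b_n)\cdot\eta)\eta^*\ \sim\ \tau\eta\eta^*\ \sim\ \tau\]
over $R_n$, through words of length at most some $l$ that is independent of $n$.

Since the ultrafilter is nonprincipal, we may take $n\ge l+2|\rho|+4q+\dim R'+7$. Proposition \ref{PropBuild} and \eqref{EqTarget} then give the required homomorphism.
\end{proof}

\section{The monodromy of a rich word}\label{SecMonodromy}

This section is devoted to Theorem \ref{ThmMonodromy}. Fix a rich word $\omega$, and let $H$ be the group of maps $\Psi_\gamma$, where $\gamma$ is a pure braid fixing $\omega$. For such $\gamma$ the pair $(\Psi_\gamma,\Psi_\gamma^Y)$ preserves $\pair{\ }{\ }$, by Lemma \ref{LemDictionary}(a).

By Lemma \ref{LemDictionary}(b), $E^Y$ is the annihilator of $V'$. So $\pair{\ }{\ }$ identifies $E^Y$ with the dual of $E$. For $f\in E$ and $y\in E^Y$ with $\pair fy=0$, define the transvection
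\[\tv(f,y):\ x\mapsto x+\pair xyf,\]
which lies in $\GL(E)$. Two transvections with $\pair f{y'}=0$ satisfy
\begin{equation}\label{EqComm}
[\tv(f,y),\tv(f',y')]=\tv(\pair{f'}{y}f,\ y').
\end{equation}

Let $P$ be a block. A geometric sum in \eqref{EqPairing} shows that
\begin{equation}\label{EqSums}
\pair{x_j}{e_P^*}=\pair{e_P}{y_j}=\begin{cases}1,&j\in P,\\0,&j\notin P.\end{cases}
\end{equation}
In particular $\pair{e_P}{e_P^*}=0$. A string of $q+1$ equal labels contains a first block $P$ and a last block $P'$, and \eqref{EqSums} gives
\begin{equation}\label{EqOverlap}
\pair{e_{P'}}{e_P^*}=-1.
\end{equation}

Now let $P$ be a block inside $I$ or $J$. Let $X_P$ and $Y_P$ be spanned by the $x_s$ and the $y_s$ with $s\notin P$. Put $Z_P=E\cap X_P$ and $Z_P^Y=E^Y\cap Y_P$. The lifted reflections $\tilde r_s$ with $s\notin P$ generate a group $\tilde G\subset\GL(X)\times\GL(Y)$. It acts trivially on $E$ and $E^Y$, and it maps onto $G(R)$. Let $N$ be the kernel. For $g\in N$, the map $g-1$ factors through maps $V\to Z_P$ and $V^*\to Z_P^Y$. This embeds $N$ as an additive subgroup of $\Hom(V,Z_P)\times\Hom(V^*,Z_P^Y)$.

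\begin{lem}\label{LemKernel}
$N=\Hom(V,Z_P)\times\Hom(V^*,Z_P^Y)$.
\end{lem}

\begin{proof}
Conjugation by $\tilde G$ acts on $N$ by precomposition. So $N$ is a module over the subring of $\End(V)\times\End(V^*)$ generated by $G(R)$. Let $E_{ij}$ denote the matrix units. For distinct $i,j,k$, the element $(e_{ij}(c)-1)(e_{jk}(1)-1)$ of this subring is $(cE_{ik},0)$, and the product in the opposite order is $(0,cE_{ki})$. Hence the subring is everything. It follows that $N=\Hom(V,Z)\times\Hom(V^*,Z^Y)$ for submodules $Z\subset Z_P$ and $Z^Y\subset Z_P^Y$.

The group $N$ acts trivially on $X_P/Z$, so $G(R)$ acts on this module. Let $z\in G(R)$ be the scalar matrix $\zeta$, which is central. For $s\notin P$ we have, in $X_P/Z$,
\[(\zeta-1)zx_s=z(\tilde r_s-1)x_s=(\tilde r_s-1)zx_s=-\Gamma(zx_s,y_s)x_s=\zeta(\zeta-1)x_s.\]
So $z$ acts as the scalar $\zeta$ on $X_P/Z$. It also acts trivially on $Z_P/Z$. As $\zeta-1$ is a unit, $Z=Z_P$. The same argument, with $\zeta^{-1}$, gives $Z^Y=Z_P^Y$.
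\end{proof}

\begin{lem}\label{LemTransvections}
The group $H$ contains $\tv(f,e_P^*)$ for all $f\in Z_P+Re_P$, and $\tv(e_P,y)$ for all $y\in Z_P^Y+Re_P^*$.
\end{lem}

\begin{proof}
Let $(u,v)$ be the label of $P$, and let $f\in Z_P$. Since $v(u)$ is a unit, Lemma \ref{LemKernel} gives $g\in N$ that acts trivially on $Y$ and satisfies $gx_i=x_i+f$ for $i\in P$. The braid $\gamma$ attached to $g$ by Lemma \ref{LemPush} fixes $\omega$. For $i\in P$ and $s\notin P$ it satisfies
\[\Psi_\gamma x_i=x_i+f+ce_P,\qquad\Psi_\gamma x_s=x_s+c_se_P,\qquad\Psi^Y_\gamma y_i=y_i+c'e_P^*,\]
with $c$ and $c'$ independent of $i$. By \eqref{EqSums},
\[\pair{\Psi_\gamma x_s}{\Psi^Y_\gamma y_i}=\pair{x_s}{y_i}+c_s.\]
The pairing is preserved, so $c_s=0$. Hence $\Psi_\gamma=\tv(f+ce_P,e_P^*)$.

Exchange the roles of $X$ and $Y$. For $y\in Z_P^Y$ we obtain a braid for which $\Psi^Y_\gamma$ is the map $y''\mapsto y''+\pair{e_P}{y''}(y+c'e_P^*)$, for some $c'$. Taking the adjoint shows that $\Psi_\gamma^{-1}=\tv(e_P,y+c'e_P^*)$.

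It remains to show that $\tv(ce_P,e_P^*)\in H$ for all $c\in R$. Apply \eqref{EqOverlap} to whichever of $I,J$ does not contain $P$. This gives $y\in Z_P^Y$ and $f\in Z_P$ with $\pair fy=c$. By \eqref{EqComm} and \eqref{EqSums}, the commutator of the two transvections found for $y$ and $f$ is $\tv(ce_P,e_P^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMonodromy}]
Number the positions of $I$ as $1,\dots,q+1$, and let $P,P'$ be its first and last blocks. Let $E_I\subset E$ be spanned by the differences $x_{j+1}-x_j$ inside $I$, and put
\[x_I=\sum_{i=1}^{q+1}\zeta^{1-i}x_i=\zeta e_P+x_{q+1}.\]
The coefficients of $x_I$ add up to $1$. So $x_I$ and the differences form a basis for the span of $x_1,\dots,x_{q+1}$. Define $E_J$ and $x_J$ in the same way. Let $E'$ be the intersection of $E$ with the span of $x_I$, $x_J$ and the $x_s$ with $s\notin I\cup J$. Some of these $x_s$ map to the standard basis of $V$, so $E'$ is free, of rank at least $2$. We have
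\[E=E_I\oplus E_J\oplus E'.\]
Choose a basis of $E$ adapted to this decomposition, and take the dual basis of $E^Y$.

Let $f$ be a multiple of a basis vector in $E_J\oplus E'$. Let $y$ be the dual of a different basis vector in $E_J\oplus E'$. The part of $f$ supported on $I$ is a multiple of $x_I$, so $f\in Z_P+Re_P$. Next write $y=\sum c_iy_i$. For consecutive positions $j,j+1$ of $I$, formula \eqref{EqPairing} gives
\[0=\pair{x_{j+1}-x_j}{y}=c_{j+1}-\zeta c_j.\]
So the part of $y$ supported on $P'$ is a multiple of $e_{P'}^*$, and $y\in Z^Y_{P'}+Re_{P'}^*$. By Lemma \ref{LemTransvections}, \eqref{EqComm} and \eqref{EqOverlap}, the group $H$ contains
\[[\tv(f,e_P^*),\tv(e_{P'},y)]=\tv(-f,y).\]

Thus $H$ contains every elementary matrix with both indices in $E_J\oplus E'$. By symmetry the same holds for $E_I\oplus E'$. The remaining elementary matrices are commutators of these, through an index in $E'$. So $H$ contains $\EL_{n-5}(R)$. This group is perfect, and hence each of its elements is induced by a product of commutators of pure braids that fix $\omega$. Such a product has writhe zero.
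\end{proof}

\section{Factors of the augmentation polynomial}\label{SecFactors}

The solutions of \eqref{EqAug} form an affine scheme of finite type that maps to $(\C^*)^3$. Let $S\subset(\C^*)^3$ be an irreducible subvariety, and let $F$ be an algebraic closure of its function field. The coordinate functions of $S$ give a point of $(F^*)^3$, which we call the generic point of $S$. If this point lies in $V_K(F)$, then $S\subset V_K$. By Chevalley's theorem the converse holds when $S$ is a component of $V_K$.

At an admissible point, the homomorphism $\{x,y\}\mapsto d\log x\wedge d\log y$ gives
\[d\log\lambda\wedge d\log\mu=d\log U\wedge d\log\nu.\]
This is impossible at the generic point of $(\C^*)^3$, and also at the generic point of a plane on which $U$ is constant. By Theorem \ref{ThmPoints}(i), every $V_K$ has dimension at most two.

\begin{proof}[Proof of Theorem \ref{ThmFactors}]
By (K2), the stated condition says that the generic point of the surface $P=0$ is admissible. If $P$ divides $\Aug_K$, this holds by Theorem \ref{ThmPoints}(i).

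Conversely, suppose that $P_1,\dots,P_m$ satisfy the condition. None of them defines the plane $U=1$. The algebraic closures of the fields $\C(P_j)$ are all isomorphic over $\C$ to one field $F$. So we obtain $m$ admissible points of $(F^*)^3$ with $U\ne1$. The knot provided by Theorem \ref{ThmPoints}(ii) has all $m$ surfaces as components of $V_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNewton}]
Let $W\subset k^*$ be the group of elements $x$ with $x^N=U^j$ for some $N\ge1$ and $j\in\Z$. The Galois group of $k$ over $\C(U)$ preserves $W$, and permutes the components of the curve $P=0$ transitively. Let $\Sigma$ be the smooth projective model of one component. By Theorem \ref{ThmFactors} and (K2), $P$ divides an augmentation polynomial if and only if
\begin{equation}\label{EqCurve}
N\{\lambda,\mu\}=\{U,\nu\}\quad\text{in }K_2(k(\Sigma))
\end{equation}
for some $N\ge1$ and $\nu\in k(\Sigma)^*$.

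Let $z\in\Sigma$ be a zero or pole of $\lambda$ or $\mu$. Make a monomial change of coordinates $(\lambda,\mu)\mapsto(f,g)$ in $\SL_2(\Z)$ so that $f$ is a unit at $z$. Then $\{\lambda,\mu\}=\{f,g\}$ up to $2$-torsion, and the tame symbol of $\{f,g\}$ at $z$ is a nonzero power of $f(z)$. By the Newton--Puiseux theorem, the values $f(z)$ and their Galois conjugates are, up to inversion, the roots of the edge polynomials. So the condition on edges says that all tame symbols of $\{\lambda,\mu\}$ lie in $W$. It follows from \eqref{EqCurve}, because the tame symbols of $\{U,\nu\}$ are powers of $U$.

Conversely, suppose that $\Sigma$ has genus zero and that the condition on edges holds. For a suitable even $N$, the tame symbols of $N\{\lambda,\mu\}$ are powers $U^{j_z}$. Weil reciprocity gives $\sum j_z=0$. So there is a rational function $\nu$ for which $\xi=N\{\lambda,\mu\}-\{U,\nu\}$ has trivial tame symbols. By \cite[Theorem 2.3]{Mil70}, $\xi\in K_2(k)$.

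Choose $z,f,g$ as above. Taking leading coefficients in a local parameter at $z$, denoted by a bar, defines a retraction $K_2(k(\Sigma))\to K_2(k)$ \cite[\S2]{Mil70}. It gives
\[\xi=N\{f(z),\bar g\}-\{U,\bar\nu\}.\]
As $f(z)\in W$, (K1) shows that $\xi=\{U,\nu'\}$ for some $\nu'\in k^*$. Hence \eqref{EqCurve} holds with $\nu\nu'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorExamples}]
In (a), the generic point of each component lifts to a solution of \eqref{EqQuiver} over an algebraically closed field. Since $Q$ is symmetric, $\sum Q_{ij}\{z_i,z_j\}=0$. Therefore
\[0=\sum_i\{z_i,1-z_i\}=\{\lambda,\mu\}-\Big\{U,\prod_iz_i^{l_i}\Big\},\]
and Theorem \ref{ThmFactors} applies. In (b), the symbol $\{\lambda,\mu\}$ is torsion on each component of the curve $A_M=0$ \cite[\S4]{CCGLS}, so Theorem \ref{ThmFactors} applies with $\nu=1$. For (c), $K_2$ of a number field is a torsion group \cite{Gar}. So $K_2(\overline{\mathbb Q})=0$ by (K1), and every algebraic point is admissible. Apply Theorem \ref{ThmPoints}(ii) with $F=\overline{\mathbb Q}$.
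\end{proof}

\end{document}
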